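\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hcrit}{\hat{h}_{\mathrm{crit}}}

\begin{document}

\title[Post-critically finite maps of bounded degree]{A polynomial bound for the number of post-critically finite maps of bounded algebraic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P45, 37P30. Secondary: 11G50, 37P05}

\begin{abstract} Fix $d\ge2$. Benedetto, Ingram, Jones and Levy showed that, up to conjugacy, there are only finitely many non-Latt\`es post-critically finite rational maps of degree $d$ whose field of moduli has degree at most $D$. We prove that their number is $O(D^{4d-4+\epsilon})$, and that $O(D^{2d-2+\epsilon})$ of them are defined over any one number field of degree $D$. As a consequence, almost all centers of hyperbolic components of disjoint type have algebraic degree exponential in the periods. These results follow from a count of the parameters of small canonical height in a marked family of endomorphisms of $\mathbb{P}^N$ over a base of any dimension.
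\end{abstract}

\maketitle

\section{Introduction}

A rational function $f:\mathbb{P}^1\to\mathbb{P}^1$ of degree $d\ge2$ is \emph{post-critically finite} (PCF) if each of its critical points has a finite forward orbit. In the moduli space $M_d$ of degree $d$ rational functions, which is an affine variety over $\mathbb{Q}$ of dimension $2d-2$ \cite{Silverman}, the PCF maps are the accepted analogue of the CM points on a Shimura variety. Away from the Latt\`es maps, they are algebraic points by Thurston's rigidity theorem \cite{DouadyHubbard}, and only finitely many of them have a given degree over $\mathbb{Q}$ \cite{BIJL}. For CM points on the $j$-line, Siegel's lower bound on class numbers gives much more than finiteness: the number of those having degree at most $D$ is bounded by a power of $D$.

The purpose of this paper is to prove the corresponding statement for PCF maps. For $f\in M_d(\Qbar)$ we write $\mathbb{Q}(f)$ for its field of moduli, that is, its residue field in $M_d$.

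\begin{thm}[cf.~Theorem \ref{thm:PCF}]\label{introthm:PCF} Let $d\ge2$ and $\epsilon>0$. There is a constant $C=C(d,\epsilon)$ such that for all $D\ge1$,
\[\#\{f\in M_d(\Qbar): f\text{ is PCF and not Latt\`es},\ [\mathbb{Q}(f):\mathbb{Q}]\le D\}\le CD^{4d-4+\epsilon}.\]
Moreover, if $L$ is a number field of degree at most $D$, then $M_d(L)$ contains at most $CD^{2d-2+\epsilon}$ non-Latt\`es PCF points.\end{thm}

Since the number of PCF maps grows exponentially with the length of the critical orbits, Theorem \ref{introthm:PCF} forces almost all of them to have very large Galois orbits. By a \emph{center of type} $(n_1,\dots,n_{2d-2})$ we mean a point of $M_d$ having $2d-2$ distinct superattracting cycles, of exact periods $n_1,\dots,n_{2d-2}$.

\begin{cor}\label{introcor:centers} Let $0<\epsilon<1$, and let $\bar n$ be the average of $n_1,\dots,n_{2d-2}$. If $\min_i n_i$ is sufficiently large, then all but a proportion $O(d^{-\epsilon\bar n})$ of the centers $f$ of type $(n_1,\dots,n_{2d-2})$ satisfy \[[\mathbb{Q}(f):\mathbb{Q}]> d^{(1-\epsilon)\bar n/2}.\]\end{cor}

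Theorem \ref{introthm:PCF} is derived from a result on general families, whose terms are defined in \S\ref{section:coordinates}.

\begin{thm}[cf.~Theorem \ref{thm:main}]\label{introthm:main} Consider a marked family of endomorphisms of $\mathbb{P}^N$ over an $m$-dimensional variety $S$ defined over a number field, and let $\hat h(t)$ be the sum of the canonical heights of the marked points at $t$. Suppose that the Weil height on $S(\Qbar)$ is $O(\hat h+1)$. Then the number of $t\in S(\Qbar)$ of degree at most $D$ with $\hat h(t)\le D^{-2-\epsilon}$ is $O(D^{2m+\epsilon})$. In a fixed field $L$ of degree at most $D$, the number of $t\in S(L)$ with $\hat h(t)\le D^{-1-\epsilon}$ is $O(D^{m+\epsilon})$.\end{thm}

The finiteness statement underlying Theorem \ref{introthm:PCF} is due to Ingram \cite{Ingram:poly} for polynomials and to Benedetto--Ingram--Jones--Levy \cite{BIJL} in general. Both papers prove that the relevant points have bounded height, so that Northcott's theorem bounds their number by $\exp(O(D^2))$. We are not aware of an earlier polynomial bound on $M_d$ for any $d$. Ingram \cite{Ingram:crit} later proved that the critical height is comparable to an ample Weil height on $M_d$, and this is the only arithmetic fact about PCF maps that we use. The Galois orbits of a generic sequence of PCF maps are known to equidistribute \cite{YuanZhang}, but that theorem is qualitative. The quantitative equidistribution theorem of Gauthier--Okuyama--Vigny \cite{GOV} concerns the set of all centers of a given type, rather than its Galois orbits. The second assertion of Theorem \ref{introthm:main} is modeled on results for a single dynamical system, namely those of Masser \cite{Masser} for an abelian variety and of Baker \cite{Baker} for a rational function. For quantitative equidistribution of small points in a single system, see \cite{FavreRiveraLetelier,Yap}.

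Points whose coordinates are roots of unity show that the exponent $m$ in Theorem \ref{introthm:main} is optimal, and that the exponent $2m$ is optimal when $m=1$. We do not expect the exponents in Theorem \ref{introthm:PCF} to be optimal. We also stress that our method does not give an exponential lower bound on the degree of \emph{every} center, as the irreducibility conjectures for Gleason-type polynomials would predict.

The proof has two parts. In \S\ref{section:coordinates} we construct, for each $n$, a system of projective coordinates on $S$ which separates points at least as well as the polynomials of degree $n$, but in which a PCF parameter has height $O((\log n)^2)$ rather than $O(n)$. For a fixed map, polynomials in the dynamical variable can be expanded in products of coordinates of iterates. This is due to Baker \cite{Baker} on $\mathbb{P}^1$ and to Looper \cite[\S2.2]{Looper} on $\mathbb{P}^N$, and Lemma \ref{lem:digits} is a version of their expansion. In a family, the coefficients of the expansion are again polynomials of large degree in the parameter. We use Siu's bigness criterion to trade these for polynomials of much smaller degree in the marked points, and then repeat the process.

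In \S\ref{section:counting} we apply the product formula to determinants formed from these coordinates. Two difficulties arise: the points lie in unrelated number fields, and they may lie on subvarieties whose degrees grow with $D$. We deal with both by working only with Hilbert functions of finite sets. A random polynomial singles out a small cluster of points whose coordinate vectors are exponentially close to a subspace of low dimension. The product formula then shows that the Galois conjugates of the cluster have a small Hilbert function, and this contradicts an extremal choice made at the outset. The application to PCF maps is given in \S\ref{section:PCF}.

\section{Definitions, Background, and Coordinates of Small Height}\label{section:coordinates}

Throughout, $K$ is a number field, and we regard $\Qbar$ as a subfield of $\mathbb{C}$. For a nonzero vector $x$ with algebraic entries, $h(x)$ is the absolute logarithmic Weil height of the corresponding point of projective space. The one exception is that for a parameter $t\in\mathbb{A}^s(\Qbar)$ we put $h(t)=h(1,t_1,\dots,t_s)$.

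\subsection{Marked families and Hilbert functions}

\begin{definition}\label{def:family} Let $S\subseteq\mathbb{A}^s$ be a locally closed subvariety defined over $K$, and write $K[t]=K[t_1,\dots,t_s]$. A \emph{marked family} of degree $d\ge2$ over $S$ consists of \begin{itemize}
\item a tuple $F=(F_0,\dots,F_N)$ of forms of degree $d$ in $X_0,\dots,X_N$ with coefficients in $K[t]$, such that $F_t$ defines a morphism $f_t:\mathbb{P}^N\to\mathbb{P}^N$ for every $t\in S(\Qbar)$, and
\item vectors $a_1,\dots,a_\ell\in K[t]^{N+1}$, none of which vanishes at any point of $S(\Qbar)$.\end{itemize}
Writing $\hat h_{f_t}$ for the canonical height of $f_t$, we set $\hat h(t)=\sum_{i=1}^\ell\hat h_{f_t}(a_i(t))$. The family \emph{satisfies the height inequality} if there is a $C_0>0$ such that \begin{equation}\label{eqn:htineq}h(t)\le C_0(\hat h(t)+1)\quad\text{for all }t\in S(\Qbar).\end{equation}\end{definition}

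For finite tuples $\mathcal{V}=(v_i)$ and $\mathcal{W}=(w_j)$ of polynomials, let $\mathcal{V}\mathcal{W}=(v_iw_j)_{i,j}$, and define powers accordingly. At a point $t$ where neither tuple vanishes, $h(\mathcal{V}\mathcal{W}(t))=h(\mathcal{V}(t))+h(\mathcal{W}(t))$. Given a marked family, we let $F^j$ denote the $j$-th iterate of $F$ and put
\[T=(1,t_1,\dots,t_s),\qquad Z_j=F^j(a_1)\cdots F^j(a_\ell)\quad(j\ge0).\]
The entries of $Z_j$ are polynomials in $t$ of degree $O(d^j)$ with no common zero on $S$. By \cite[Theorem 3.1]{CallSilverman}, the canonical height $\hat h_{f_t}$ differs from the Weil height on $\mathbb{P}^N$ by $O(h(t)+1)$. Hence there is a $C_1$ such that \begin{equation}\label{eqn:CS}|h(Z_j(t))-d^j\hat h(t)|\le C_1(h(t)+1)\end{equation} for all $j\ge0$ and all $t\in S(\Qbar)$.

For a finite set $A\subset\mathbb{C}^s$, let $H_A(n)$ be the dimension of the space of functions on $A$ given by polynomials of degree at most $n$. Then $H_A(n)=|A|$ when $n\ge|A|-1$. If $A\subset S$ and $\dim S=m$, then $H_A(n)=O(n^m)$, with a constant depending only on $S$. We will also use that for positive integers $\lambda$ and $n$, \begin{equation}\label{eqn:doubling}H_A(\lambda n)\le\lambda^sH_A(n).\end{equation} Indeed, $H_A(n)$ is the number of standard monomials of degree at most $n$ for the ideal of $A$ in a graded monomial order. A divisor of a standard monomial is standard. Dividing each exponent by $\lambda$ and rounding down therefore sends the standard monomials of degree at most $\lambda n$ to those of degree at most $n$, and the fibers of this map have at most $\lambda^s$ elements.

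\subsection{The special coordinates}

For the rest of this section we fix a marked family satisfying the height inequality, over a geometrically irreducible $S$ of dimension $m\ge1$.

\begin{prop}\label{prop:coordinates} There are a dense open subset $U\subseteq S$ defined over $K$ and a positive integer $C_2$ with the following property. For every $n\ge2$ there is a tuple $\psi_n$ of at most $\exp(C_2(\log n)^2)$ polynomials in $K[t]$, of degree at most $C_2n$ and with no common zero on $U$, such that:
\begin{itemize}
\item[(i)] for every finite $A\subset U(\Qbar)$, the vectors $\psi_n(t)$ with $t\in A$ span a space of dimension at least $H_A(n)$;
\item[(ii)] $h(\psi_n(t))\le C_2\big((\log n)^2+n\hat h(t)\big)$ for all $t\in U(\Qbar)$.
\end{itemize}\end{prop}

Given a dense open $U\subseteq S$, write $\mathcal{V}\preceq\mathcal{W}$ if there is a nowhere vanishing function $u$ on $U(\Qbar)$ such that, for every entry $v$ of $\mathcal{V}$, the function $uv$ is a linear combination of the entries of $\mathcal{W}$ with constant coefficients. This relation is transitive, is compatible with products, and persists when $U$ is shrunk. Note that $T^a\preceq T^b$ whenever $a\le b$.

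Our first lemma is the expansion of \cite{Baker,Looper}, with the dependence on $t$ recorded. Put $e_r=N(d^r-1)$, so that $e_r=de_{r-1}+N(d-1)$.

\begin{lem}\label{lem:digits} There are a dense open $U\subseteq S$ and a positive integer $c_1$ such that for all $j\ge0$ and $r\ge1$, \[Z_j^{e_r}\preceq T^{c_1e_r}\prod_{i=0}^{r-1}Z_{j+i}^{N(d-1)}.\]\end{lem}

\begin{proof} By Macaulay's theorem \cite{Macaulay}, the ideal generated by $N+1$ forms of degree $d$ in $N+1$ variables with no nontrivial common zero contains every form of degree $(N+1)(d-1)+1=d+N(d-1)$. Apply this over $K(S)$ and clear denominators. We obtain an integer $c\ge1$ and a polynomial $g\in K[t]$, not identically zero on $S$, such that each monomial $X^\alpha$ of degree at least $d+N(d-1)$ satisfies
\[g(t)X^\alpha=\sum_{i=0}^NG_{\alpha,i}(t,X)F_i(t,X)\quad\text{for }t\in S,\]
where $G_{\alpha,i}$ is homogeneous of degree $|\alpha|-d$ in $X$ and has degree at most $c$ in $t$. Let $U$ be the locus in $S$ where $g\ne0$.

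If $|\alpha|=de+N(d-1)$, we may use this identity $e$ times in succession. It follows that $g^eX^\alpha$ is a linear combination of products of a monomial of degree at most $ce$ in $t$, a monomial of degree $N(d-1)$ in $X$, and a monomial of degree $e$ in $F_0,\dots,F_N$. Substitute $X=F^j(a_i)$ and take the product over $1\le i\le\ell$. With $c_1=\ell c$, this gives
\[Z_j^{de+N(d-1)}\preceq T^{c_1e}Z_j^{N(d-1)}Z_{j+1}^e.\]
The lemma follows by applying this with $e=e_{r-1},\dots,e_0$ in turn, as $e_0=0$ and $e_0+\dots+e_{r-1}\le e_r$.\end{proof}

It is important that $c_1$ does not depend on $j$. The next lemma goes in the opposite direction, and is where the height inequality enters.

\begin{lem}\label{lem:big} For every positive integer $\lambda$, there are an integer $j\ge0$, a dense open $U\subseteq S$, and a finite tuple $B$ of elements of $K[t]$ with no common zero on $U$, such that \[T^{\lambda e}\preceq BZ_j^e\] for all sufficiently large $e$.\end{lem}

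\begin{proof} Choose $j$ so that $\mu:=d^j/C_0-C_1>2\lambda m$. By (\ref{eqn:htineq}) and (\ref{eqn:CS}), \begin{equation}\label{eqn:expansion}h(Z_j(t))\ge\mu h(t)-O(1)\end{equation} on $S(\Qbar)$. The tuples $T$ and $Z_j$ define morphisms from $S$ to projective spaces $\mathbb{P}^s$ and $\mathbb{P}^M$. Let $Y$ be the normalization of the closure of $S$ in $\mathbb{P}^s\times\mathbb{P}^M$, and let $\mathcal{M}$ and $\mathcal{L}$ be the pullbacks to $Y$ of $\mathcal{O}(1)$ from the first and second factors. Both are nef, and $\mathcal{M}^m>0$.

On an irreducible curve $\Gamma\subseteq Y_{\Qbar}$ meeting the preimage of $S$, the inequality (\ref{eqn:expansion}) says that the height attached to $\mathcal{L}-\mu\mathcal{M}$ is bounded below. Thus $(\mathcal{L}-\mu\mathcal{M})\cdot\Gamma\ge0$. This applies to general complete intersections of very ample divisors, so by continuity $\mathcal{L}-\mu\mathcal{M}$ has non-negative intersection with any product of $m-1$ nef classes. Consequently
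\[\mathcal{L}^m\ge\mu\,\mathcal{L}^{m-1}\cdot\mathcal{M}\ge\dots\ge\mu^m\mathcal{M}^m>0.\]
Siu's criterion \cite[Theorem 2.2.15]{Lazarsfeld} states that a difference $P-Q$ of nef classes is big if $P^m>mP^{m-1}\cdot Q$. Hence $\mathcal{L}-2\lambda\mathcal{M}$ is big, and $c(\mathcal{L}-2\lambda\mathcal{M})$ has a nonzero section $\sigma$ over $K$ for some $c\ge1$.

Let $z$ be an entry of $Z_j$ which is not identically zero on $S$. We use $z$ and the entry $1$ of $T$ to trivialize $\mathcal{L}$ and $\mathcal{M}$ generically, and thereby view sections as rational functions. The module $\bigoplus_{e\ge0}H^0(Y,e\mathcal{L})$ is finitely generated over the homogeneous coordinate ring of $\mathbb{P}^M$. Let $B'$ be a finite tuple of homogeneous generators, one of which is $1$. As $1$ is an entry of $Z_j/z$, the span of $B'(Z_j/z)^e$ contains $H^0(Y,e'\mathcal{L})$ for every $0\le e'\le e$.

Now let $e\ge c$ and $i=\lfloor e/c\rfloor$. Then $ci\le e\le 2ci$, so the entries of $\sigma^iT^{\lambda e}$ lie in $H^0(Y,ci\mathcal{L})$, and hence in the span of $B'(Z_j/z)^e$. We let $B$ be the product of $B'$ and a common denominator of its entries, and take $U$ to be a dense open set on which this denominator, $z$ and $\sigma$ are regular and nowhere zero.\end{proof}

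\begin{proof}[Proof of Proposition \ref{prop:coordinates}] Let $c_1$ be as in Lemma \ref{lem:digits}, and apply Lemma \ref{lem:big} with $\lambda=(d+1)c_1$. Let $U$ be the intersection of the two open sets, and write $\Pi_r=\prod_{i=0}^{r-1}Z_{j+i}^{N(d-1)}$. Since $e_{r+1}\le(d+1)e_r$ for $r\ge1$, there is an $r_0\ge1$ such that
\[T^{c_1e_{r+1}}\preceq BZ_j^{e_r}\preceq B\,\Pi_r\,T^{c_1e_r}\]
for all $r\ge r_0$. Given $n\ge2$, let $r\ge r_0$ be minimal with $c_1e_{r+1}\ge n$, so that $d^r=O(n)$. By induction,
\[T^n\preceq\psi_n:=T^{c_1e_{r_0}}\prod_{i=r_0}^rB\,\Pi_i.\]
The vectors $T^n(t)$ with $t\in A$ span a space of dimension $H_A(n)$, which gives (i). The tuple $\psi_n$ is a product of $O(r^2)$ tuples of bounded length, and its entries have degree $O(\sum_{i\le r}d^i)=O(n)$. Finally, (\ref{eqn:CS}) gives \[h(\psi_n(t))=O\big(r^2(h(t)+1)+d^r\hat h(t)\big),\] and (ii) follows from (\ref{eqn:htineq}).\end{proof}

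\section{Counting parameters of small height}\label{section:counting}

\subsection{Clusters of nearly dependent points}

In this subsection everything takes place over $\mathbb{C}$, and $\|\cdot\|$ is the Euclidean norm. The first lemma is the complex form of a theorem of Forster \cite{Forster}. We include the short proof.

\begin{lem}\label{lem:Forster} Let $(v_y)_{y\in A}$ be a finite family of more than $k$ vectors in $\mathbb{C}^k$, any $k$ of which are linearly independent. There is an $M\in\mathrm{SL}_k(\mathbb{C})$ such that the unit vectors $w_y=Mv_y/\|Mv_y\|$ satisfy \[\sum_{y\in A}|\langle w_y,w\rangle|^2=\frac{|A|}{k}\|w\|^2\quad\text{for all }w\in\mathbb{C}^k.\]\end{lem}

\begin{proof} Let $\Phi(M)=\sum_y\log\|Mv_y\|$. For a given $M\in\mathrm{SL}_k(\mathbb{C})$, consider the $k$ shortest of the vectors $Mv_y$. The corresponding $v_y$ form one of finitely many bases of $\mathbb{C}^k$. Hence there is a $c>0$ independent of $M$ such that the product of these $k$ lengths is at least $c$ (by Hadamard's inequality), and the largest of them is at least $c\|M\|$. Therefore $\Phi(M)\ge(|A|-k)\log\|M\|-O(1)$, and $\Phi$ attains a minimum. At a minimum $M$, differentiating $\Phi(\exp(xP)M)$ at $x=0$ gives $\sum_y\langle Pw_y,w_y\rangle=0$ for every Hermitian $P$ of trace zero. Thus $\sum_yw_yw_y^*$ is a scalar matrix, and its trace is $|A|$.\end{proof}

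The cluster in the next lemma is the set on which a Gaussian random polynomial is unusually large. This way of selecting a subset is familiar from the rounding of semidefinite programs \cite{KMS}.

\begin{lem}\label{lem:cluster} Let $A\subset\mathbb{C}^s$ be finite, and let $k,b$ be positive integers with $2\le k<|A|$. Let $\psi$ be a tuple of polynomials of degree at most $n_1$ with no common zero on $A$, let $u(y)=\psi(y)/\|\psi(y)\|$, and let $n_2\ge n_1+kb$. There are a nonempty set $E\subseteq A$ and a linear subspace $V$ such that, with $\beta=|E|/|A|$,
\[\beta<\frac{16}{k},\qquad\dim V\le6\beta H_A(n_2),\]
and \begin{equation}\label{eqn:close}\operatorname{dist}(u(y),V)\le H_A(n_2)\exp\left(-\frac{b}{12\log k}\right)\quad\text{for all }y\in E.\end{equation}\end{lem}

\begin{proof} Choose a linear form $l$ which is injective on $A$, and apply Lemma \ref{lem:Forster} to the vectors $v_y=(1,l(y),\dots,l(y)^{k-1})$. Define a weight on $A$ by \[\omega(y)=\|\psi(y)\|\cdot\|Mv_y\|^b.\] Let $(Q_i)$ be a basis of the space of functions on $A$ given by polynomials of degree at most $n_2$. Choose $R\subseteq A$ of size $H_A(n_2)$ so as to maximize $|\det(Q_i(z)/\omega(z))_{i,\,z\in R}|$. By Cramer's rule, there are numbers $c_{y,z}$ with $|c_{y,z}|\le1$ such that \begin{equation}\label{eqn:interp}\frac{Q(y)}{\omega(y)}=\sum_{z\in R}c_{y,z}\frac{Q(z)}{\omega(z)}\end{equation} for all $y\in A$ and all polynomials $Q$ of degree at most $n_2$.

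Let $\xi$ be a standard complex Gaussian vector in $\mathbb{C}^k$, and put $q(y)=\langle w_y,\xi\rangle$. Then $|q(y)|^2>x$ with probability $\exp(-x)$ for each $x\ge0$. Let $\tau=6\log k$, and define
\[E=\{y\in A:|q(y)|^2>\tau\},\qquad R'=\{z\in R:|q(z)|^2>\tau-1\}.\]
The random variables $\beta=|E|/|A|$ and $\gamma=|R'|/|R|$ satisfy $\mathbb{E}\beta=k^{-6}$ and $\mathbb{E}\gamma<3k^{-6}$.

We next bound $\mathbb{E}\beta^2$. For each $x\in A$, Lemma \ref{lem:Forster} shows that at most $4|A|/k$ points $y$ have $|\langle w_x,w_y\rangle|>1/2$. For any other $y$, we have $|q(x)|^2+|q(y)|^2\le\frac32\|\xi'\|^2$, where $\xi'$ is the orthogonal projection of $\xi$ to the plane spanned by $w_x$ and $w_y$. The probability that both $x$ and $y$ lie in $E$ is then at most
\[\operatorname{Prob}\big(\|\xi'\|^2>8\log k\big)=(1+8\log k)k^{-8}\le4k^{-7}.\]
Altogether $\mathbb{E}\beta^2\le8k^{-7}$, and therefore \[\mathbb{E}\left(\beta-\frac{k\beta^2}{16}-\frac{\gamma}{6}\right)>0.\] We fix a value of $\xi$ for which the quantity in parentheses is positive. Then $0<\beta<16/k$ and $\gamma<6\beta$.

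Let $V$ be the span of the vectors $u(z)$ with $z\in R'$, so that $\dim V\le6\beta H_A(n_2)$. The entries of $\psi(y)\langle Mv_y,\xi\rangle^b$ are polynomials in $y$ of degree at most $n_2$. For $y\in E$, (\ref{eqn:interp}) therefore gives
\[u(y)=\sum_{z\in R}c_{y,z}\left(\frac{q(z)}{q(y)}\right)^bu(z).\]
Each term with $z\notin R'$ has norm at most $(1-1/\tau)^{b/2}\le\exp(-b/(2\tau))$, which proves (\ref{eqn:close}).\end{proof}

\subsection{Main theorem}

\begin{thm}[cf.~Theorem \ref{introthm:main}]\label{thm:main} Let $S$ have dimension $m$, and consider a marked family over $S$, defined over $K$, which satisfies the height inequality. For every $\epsilon>0$ there is a constant $C$ such that for all $D\ge1$:
\begin{itemize}
\item[(a)] at most $CD^{2m+\epsilon}$ points $t\in S(\Qbar)$ satisfy $[K(t):K]\le D$ and $\hat h(t)\le D^{-2-\epsilon}$;
\item[(b)] if $[L:K]\le D$, then at most $CD^{m+\epsilon}$ points $t\in S(L)$ satisfy $\hat h(t)\le D^{-1-\epsilon}$.
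\end{itemize}\end{thm}

\begin{proof} We induct on $m$, the case $m=0$ being clear. The height inequality is inherited by subvarieties of $S$, and replacing $K$ by a finite extension (and $L$ by the compositum) does not increase relative degrees. We may thus assume that $S$ is geometrically irreducible, and count only the points lying in the open set $U$ of Proposition \ref{prop:coordinates}. Call the set of these points $A_0$. By (\ref{eqn:htineq}) and Northcott's theorem, $|A_0|$ is bounded in terms of $D$, so we may also assume that $D$ is as large as we like.

Put $\theta=1+\epsilon$ and $C_3=(C_2+1)^s$, and fix a real number $\kappa\ge2$ such that \begin{equation}\label{eqn:kappa}(12C_3)^\theta\left(1+\frac1\epsilon\right)\left(\frac{16}{\kappa}\right)^\epsilon<1.\end{equation} Let
\[(k,n)=\begin{cases}(\lceil\kappa D\rceil,\lceil D^{2+\epsilon}\rceil)&\text{in case (a)},\\ (\lceil\kappa\rceil,\lceil D^{1+\epsilon}\rceil)&\text{in case (b)}.\end{cases}\]
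We will prove that \begin{equation}\label{eqn:goal}|A_0|\le H_{A_0}(n)^\theta.\end{equation} Since $H_{A_0}(n)=O(n^m)$, and since decreasing $\epsilon$ only enlarges $A_0$, this implies the theorem.

In case (a), call a subset of $A_0$ \emph{admissible} if it is stable under $\mathrm{Gal}(\Qbar/K)$. In case (b), call every subset admissible. In both cases $A_0$ is admissible, and we may assume that it is nonempty. Choose a nonempty admissible set $A$ maximizing $|A|/H_A(n)^\theta$. Thus \begin{equation}\label{eqn:extremal}\frac{|A'|}{|A|}\le\left(\frac{H_{A'}(n)}{H_A(n)}\right)^\theta\quad\text{for every admissible }A'.\end{equation} If $|A|\le k$, then $H_A(n)=|A|$, so the maximum is at most $1$ and (\ref{eqn:goal}) holds. We suppose that $|A|>k$ and derive a contradiction.

Apply Lemma \ref{lem:cluster} to $A$ with $\psi=\psi_n$, $b=\lfloor n/k\rfloor$ and $n_2=(C_2+1)n$. We obtain a set $E\subseteq A$ of density $0<\beta<16/k$, and a subspace $V$ whose dimension $r$ satisfies \begin{equation}\label{eqn:rank}r\le6C_3\beta H_A(n)\end{equation} by (\ref{eqn:doubling}). For $y\in E$, the distance from $u(y)$ to $V$ is at most $\exp(-\nu)$, where \[\nu=\frac{b}{12\log k}-\log H_A(n_2)\gg\frac{D^{1+\epsilon}}{\log D}.\]
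Let $h_2$ be the projective height formed with Euclidean norms at the archimedean places, and let $h_0$ be the maximum of $h_2(\psi_n(y))$ over $y\in A$. As $n\hat h(y)\le2$ on $A$, Proposition \ref{prop:coordinates} gives $h_0=O((\log D)^2)$. For large $D$ we therefore have \begin{equation}\label{eqn:nu}\nu\ge2D\big([K:\mathbb{Q}]h_0+1\big).\end{equation}

We now bring in the product formula. Let $K'/K$ be a finite Galois extension over which all points of $A$ are defined, containing $L$ in case (b), and let $G=\mathrm{Gal}(K'/K)$. Let $A'$ be any nonempty subset of $A$, and put $\rho=H_{A'}(n)$. By Proposition \ref{prop:coordinates}(i), there are $y_1,\dots,y_\rho\in A'$ such that $\psi_n(y_1)\wedge\dots\wedge\psi_n(y_\rho)\ne0$. This exterior product has non-negative height, and at every place its norm is at most the product of the norms of its factors. Discarding the contributions of the finite places, and of the complex embeddings of $K'$ that are not the identity on $K$, we get
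\begin{equation}\label{eqn:lower}\frac1{|G|}\sum_{\sigma\in G}\log\Delta_\sigma\ge-[K:\mathbb{Q}]\rho h_0,\qquad\text{where }\Delta_\sigma=\|u(\sigma y_1)\wedge\dots\wedge u(\sigma y_\rho)\|\le1.\end{equation}
Let $j_\sigma$ be the number of indices $i$ with $\sigma y_i\in E$. Decompose each of the corresponding unit vectors into its component in $V$ and an orthogonal component of norm at most $\exp(-\nu)$, and expand the exterior product. Any term having more than $r$ factors in $V$ vanishes, and so \begin{equation}\label{eqn:upper}\log\Delta_\sigma\le\rho\log2-\nu(j_\sigma-r).\end{equation}

\emph{Case} (b). Take $A'=E$. We have $j_\sigma=\rho$ for every $\sigma$ fixing $L$, and these form a proportion at least $1/D$ of $G$. Hence (\ref{eqn:lower}) and (\ref{eqn:upper}) give $\nu(\rho-r)\le D\rho([K:\mathbb{Q}]h_0+1)$. By (\ref{eqn:nu}), it follows that $H_E(n)=\rho\le2r$. Now (\ref{eqn:extremal}) and (\ref{eqn:rank}) yield $\beta\le(12C_3\beta)^\theta$. As $0<\beta<16/\kappa$, this contradicts (\ref{eqn:kappa}).

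\emph{Case} (a). For $0<p\le1$, let $A_p$ be the union of the Galois orbits $O\subseteq A$ such that $|O\cap E|\ge p|O|$. Each $A_p$ is admissible, and \[|E|=\int_0^1|A_p|\,dp.\] Since every orbit has at most $D$ elements, $A_p=A_{1/D}$ for $p\le1/D$. Suppose that $p\ge1/D$ and that $A_p$ is nonempty, and take $A'=A_p$. For each $i$, a proportion at least $p$ of the $\sigma\in G$ send $y_i$ into $E$, so the average of $j_\sigma$ over $G$ is at least $p\rho$. By (\ref{eqn:lower}), (\ref{eqn:upper}) and (\ref{eqn:nu}),
\[p\rho-r\le\frac{\rho([K:\mathbb{Q}]h_0+1)}{\nu}\le\frac{\rho}{2D}\le\frac{p\rho}{2}.\]
Thus $H_{A_p}(n)\le2r/\max\{p,1/D\}$ for all $0<p\le1$. Using (\ref{eqn:extremal}) and (\ref{eqn:rank}), we conclude that
\[\beta=\int_0^1\frac{|A_p|}{|A|}\,dp\le(12C_3\beta)^\theta\int_0^1\frac{dp}{\max\{p,1/D\}^\theta}\le(12C_3\beta)^\theta\left(1+\frac1\epsilon\right)D^\epsilon.\]
As $0<\beta D<16/\kappa$, this again contradicts (\ref{eqn:kappa}).\end{proof}

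\section{A polynomial bound for post-critically finite maps}\label{section:PCF}

The \emph{critical height} of $f\in M_d(\Qbar)$ is \[\hcrit(f)=\sum_{i=1}^{2d-2}\hat h_f(c_i),\] where $c_1,\dots,c_{2d-2}$ are the critical points of $f$, listed with multiplicity. It vanishes exactly when $f$ is PCF. Let $M_d^\circ$ be the set of non-Latt\`es points of $M_d$. Latt\`es maps are characterized by their ramification over a post-critical set of at most four points \cite{Milnor}, so $M_d^\circ$ is a constructible set defined over $\mathbb{Q}$. Fix an embedding of $M_d$ in projective space, with associated Weil height $h_{M_d}$. The main theorem of Ingram \cite{Ingram:crit} provides a constant $C$ such that \begin{equation}\label{eqn:Ingram}h_{M_d}(f)\le C(\hcrit(f)+1)\quad\text{for all }f\in M_d^\circ(\Qbar).\end{equation}

\begin{thm}[cf.~Theorem \ref{introthm:PCF}]\label{thm:PCF} Let $W\subseteq M_d^\circ$ be a constructible set of dimension $m$ defined over $\mathbb{Q}$, and let $\epsilon>0$. There is a constant $C=C(W,\epsilon)$ such that for all $D\ge1$,
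\[\#\{f\in W(\Qbar):[\mathbb{Q}(f):\mathbb{Q}]\le D,\ \hcrit(f)\le D^{-2-\epsilon}\}\le CD^{2m+\epsilon},\]
and such that for every number field $L$ of degree at most $D$,
\[\#\{f\in W(L):\hcrit(f)\le D^{-1-\epsilon}\}\le CD^{m+\epsilon}.\]\end{thm}

\begin{proof} Let $\mathcal{P}$ be the variety of tuples $(F,a_1,\dots,a_{2d-2})$, where $F$ is a pair of coprime binary forms of degree $d$, and the $a_i$ are nonzero vectors lifting the critical points of the corresponding rational function, listed with multiplicity. It is a locally closed subvariety of an affine space $\mathbb{A}^s$ over $\mathbb{Q}$, and it carries a tautological marked family for which $\hat h(t)=\hcrit(f_t)$. The natural morphism $\mathcal{P}\to M_d$ is surjective.

Choose a closed point in the fiber of this morphism over a generic point of $W$, and spread it out. By Noetherian induction, we can write $W$ as a finite union of locally closed affine subvarieties $W_i$, each admitting a locally closed subvariety $S_i\subseteq\mathcal{P}$ over $\mathbb{Q}$ such that $S_i\to W_i$ is finite and surjective. The coordinate functions on $S_i$ are integral over $\mathbb{Q}[W_i]$, so $h(t)=O(h_{M_d}(f_t)+1)$ on $S_i(\Qbar)$. By (\ref{eqn:Ingram}), the marked family over $S_i$ satisfies the height inequality.

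There is an integer $c$ such that every $f\in W(\Qbar)$ lifts to a point of some $S_i$ having degree at most $c$ over $\mathbb{Q}(f)$. The first bound now follows from Theorem \ref{thm:main}(a), applied with $cD$ and $\epsilon/2$ in place of $D$ and $\epsilon$. (We have $D^{-2-\epsilon}\le(cD)^{-2-\epsilon/2}$ for large $D$, and bounded $D$ is covered by (\ref{eqn:Ingram}) and Northcott's theorem.)

For the second bound the lifts need not lie in a common field of degree $O(D)$, so we first descend the coordinates of Proposition \ref{prop:coordinates}. Observe that the proof of Theorem \ref{thm:main} uses only Northcott's theorem and the conclusion of that proposition. By induction on the dimension, and after extending the ground field to some $K$, it is thus enough to establish that conclusion, with $\hcrit$ in place of $\hat h$, on a dense open subset of a geometrically irreducible $W'\subseteq M_d^\circ$. Embed $M_d$ in an affine space with coordinates $x$. Shrinking $W'$ and enlarging $K$, we may assume that $W'$ is affine and that there is a finite \'etale morphism $\pi:S\to W'$ of some degree $c$, where $S\subseteq\mathcal{P}$ is geometrically irreducible, satisfies the height inequality, and equals the open set $U$ of Proposition \ref{prop:coordinates}. We include the functions $x\circ\pi$ among the coordinates $t$ on $S$.

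For a vector $\eta$ of indeterminates, let $\Psi_n(x)$ be the tuple of coefficients of the form \[\prod_{t\in\pi^{-1}(x)}\eta\cdot\psi_n(t).\] Its length is $\exp(O((\log n)^2))$, and its entries are regular functions over $K$ with no common zero on $W'$. They are polynomials of degree $O(n)$ in a fixed finite set of regular functions, namely the elementary multisymmetric functions of the points of the fiber. After shrinking $W'$ once more and multiplying $\Psi_n$ by a power of a fixed nowhere vanishing common denominator, they become polynomials in $x$ of degree $O(n)$. Since a product of $c$ linear forms has height at most the sum of their heights plus $\log c!$, we get \[h(\Psi_n(x))=O\big((\log n)^2+n\hcrit(x)\big).\] Finally, recall from the proof of the proposition that $T^n\preceq\psi_n$, say with the nowhere vanishing function $u$. For each polynomial $P(x)$ of degree at most $n$, we may choose $\eta$ with $\eta\cdot\psi_n=u\cdot(P\circ\pi)$. Hence the span of $\Psi_n$ contains $\tilde uP^c$, where $\tilde u(x)=\prod_{t\in\pi^{-1}(x)}u(t)$ up to the power of the denominator. The $c$-th powers of the polynomials of degree at most $n$ span all polynomials of degree at most $cn$. Thus $\Psi_n$ has both properties (i) and (ii) on $W'$, and the argument for Theorem \ref{thm:main}(b) gives the second bound.\end{proof}

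Theorem \ref{introthm:PCF} is the case $W=M_d^\circ$. Taking $W$ to be the locus of polynomials shows that there are $O(D^{2d-2+\epsilon})$ conjugacy classes of PCF polynomials of degree $d$ whose field of moduli has degree at most $D$.

\begin{proof}[Proof of Corollary \ref{introcor:centers}] Gauthier, Okuyama and Vigny \cite{GOV} prove that, once $\min_in_i$ is large, the number of hyperbolic components of $M_d(\mathbb{C})$ whose maps have $2d-2$ distinct attracting cycles of exact periods $n_1,\dots,n_{2d-2}$ is at least $c\,d^{(2d-2)\bar n}$, for a constant $c=c(d)>0$. Each such component contains a center of type $(n_1,\dots,n_{2d-2})$. A center is PCF and is not a Latt\`es map, so it lies in $M_d^\circ(\Qbar)$. By Theorem \ref{introthm:PCF} with $D=d^{(1-\epsilon)\bar n/2}$, the number of centers of degree at most $D$ is
\[O\big(D^{4d-4+\epsilon}\big)=O\big(d^{(1-\epsilon)(2d-2+\epsilon/2)\bar n}\big)=O\big(d^{(2d-2)\bar n-\epsilon\bar n}\big).\qedhere\]\end{proof}

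\begin{thebibliography}{99}

\bibitem{Baker} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem{BIJL} R.~Benedetto, P.~Ingram, R.~Jones and A.~Levy, \emph{Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps}, Duke Math. J. \textbf{163} (2014), 2325--2356.

\bibitem{CallSilverman} G.~Call and J.~H.~Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem{DouadyHubbard} A.~Douady and J.~H.~Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem{FavreRiveraLetelier} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

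\bibitem{Forster} J.~Forster, \emph{A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. \textbf{65} (2002), 612--625.

\bibitem{GOV} T.~Gauthier, Y.~Okuyama and G.~Vigny, \emph{Hyperbolic components of rational maps: quantitative equidistribution and counting}, Comment. Math. Helv. \textbf{94} (2019), 347--398.

\bibitem{Ingram:poly} P.~Ingram, \emph{A finiteness result for post-critically finite polynomials}, Int. Math. Res. Not. (2012), 524--543.

\bibitem{Ingram:crit} P.~Ingram, \emph{The critical height is a moduli height}, Duke Math. J. \textbf{167} (2018), 1311--1346.

\bibitem{KMS} D.~Karger, R.~Motwani and M.~Sudan, \emph{Approximate graph coloring by semidefinite programming}, J. ACM \textbf{45} (1998), 246--265.

\bibitem{Lazarsfeld} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Looper} N.~R.~Looper, \emph{Arakelov--Green's functions for dynamical systems on projective varieties}, arXiv preprint, 2024.

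\bibitem{Macaulay} F.~S.~Macaulay, \emph{The algebraic theory of modular systems}, Cambridge University Press, 1916.

\bibitem{Masser} D.~W.~Masser, \emph{Small values of the quadratic part of the N\'eron--Tate height on an abelian variety}, Compositio Math. \textbf{53} (1984), 153--170.

\bibitem{Milnor} J.~Milnor, \emph{On Latt\`es maps}, in: Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.

\bibitem{Silverman} J.~H.~Silverman, \emph{The space of rational maps on $\mathbb{P}^1$}, Duke Math. J. \textbf{94} (1998), 41--77.

\bibitem{Yap} J.~W.~Yap, \emph{Quantitative equidistribution of small points for canonical heights}, arXiv preprint, 2024.

\bibitem{YuanZhang} X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\end{thebibliography}

\end{document}
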